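\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\hypersetup{hidelinks}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\Heis}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sV}{\mathsf V}
\newcommand{\st}{\mathsf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bb}{\mathbf b}
\newcommand{\bS}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
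\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}

\title{A Homology Theory of $3$-Manifolds Categorifying the\\
Witten--Reshetikhin--Turaev Invariants at Odd Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ell\ge3$ be odd. To every closed connected oriented $3$-manifold $Y$ we attach a finite-dimensional $\mathbb F_2$-vector space $\HH_\ell(Y)$, and we prove that it is a topological invariant. For an integral homology sphere it is relatively $\Z$-graded. Its Poincar\'e polynomial at a primitive $2\ell$-th root of unity is then the $SO(3)$ Witten--Reshetikhin--Turaev invariant, up to a power of that root. If $H_1(Y)$ is finite of order prime to $\ell$, the same holds for a cyclic grading, with an extra factor $|H_1(Y)|$. The space $\HH_\ell(Y)$ consists of the morphisms between two matrix factorizations, one for each half of a Heegaard splitting. They are defined over a strand algebra in which an arc may carry many particles. An arc carrying $\ell$ particles is contractible, and this yields invariance under handle slides. The construction is algebraic and does not need $\ell$ to be prime. Cobordism maps and an absolute grading are not constructed.
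\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}
Crane and Frenkel \cite{CF} predicted that the quantum invariants of $3$-manifolds at a root of unity are Euler characteristics of homology theories. Khovanov \cite{Kh} proposed hopfological algebra with this goal in view, and Qi \cite{QiHopf} laid its foundations. The program has produced categorifications of quantum $\mathfrak{sl}_2$ at prime roots of unity \cite{KQ,EQ} and colored homologies of links in $S^3$ \cite{QRSW}. Recently Qi \cite{QiCell} gave conditions under which the relevant Grothendieck groups have their expected bases, and showed that they may otherwise contain torsion.

The passage from links to closed $3$-manifolds has been missing. Invariance of the Witten--Reshetikhin--Turaev (WRT) invariant under handle slides holds only at a root of unity, and the difficulty is to lift this identity to a homotopy equivalence. We do so for Heegaard splittings.

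\subsection{The main theorem}
Fix an odd integer $\ell\ge3$. Let $\tau_\ell(Y)$ be the $SO(3)$ WRT invariant at a primitive $\ell$-th root of unity, normalized by $\tau_\ell(S^3)=1$.

\begin{thm*}[\ref{thm:invariant} and \ref{thm:euler}]
Every closed connected oriented $3$-manifold $Y$ has a finite-dimensional $\mathbb F_2$-vector space $\HH_\ell(Y)$, computed from a Heegaard splitting and independent of it up to isomorphism, with the following properties.
\begin{enumerate}
\item[(i)] $\HH_\ell(S^3)\cong\mathbb F_2$ and $\HH_\ell(Y\#Y')\cong\HH_\ell(Y)\otimes\HH_\ell(Y')$.
\item[(ii)] If $H_1(Y)$ is finite of order prime to $\ell$, then $\HH_\ell(Y)$ has an invariant relative $\Z/2\ell$-grading, and
\begin{equation}\label{eq:main}
\sum_i \xi^i\dim\HH^i_\ell(Y)=\xi^k\,|H_1(Y)|\,\tau_\ell(Y)\qquad\text{for some }k\in\Z.
\end{equation}
Here $\xi$ is a primitive $2\ell$-th root of unity that does not depend on $Y$.
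\item[(iii)] If $H_1(Y)=0$, this grading lifts to an invariant relative $\Z$-grading.
\end{enumerate}
\end{thm*}

The integer $k$ records the choice of an origin for the relative grading. An identity such as \eqref{eq:main} could of course be arranged artificially, so the content of the theorem lies in the construction. We attach a triangulated category to a surface and an object $L_V$ to each handlebody $V$ that it bounds. For $Y=V\cup V'$ we set
\[
\HH_\ell(Y)=H^*\Hom(L_V,L_{V'}).
\]
The invariant $\tau_\ell$ enters neither this definition nor the proof of invariance.

\subsection{Why a root of unity is needed}
Graded matrix factorizations of $x^\ell$ form the stable category of graded $\kk[\partial]/(\partial^\ell)$-modules, which for prime $\ell$ is the base category of hopfological algebra. We use the potential
\[
W=x_1^\ell+\dots+x_n^\ell
\]
for $n$ particles distributed over arcs in a surface. Additivity of $W$ takes the place of the comultiplication, so $\ell$ need not be the characteristic.

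As a function of the elementary symmetric polynomials, $W$ has no critical point once a single arc carries $\ell$ particles. This lifts the relation $E^\ell=0$. A handlebody object carries $\ell-1$ particles on each meridian. A handle slide changes it only by terms with at least $\ell$ particles on one arc, and these terms are contractible.

The handlebody objects resemble the rank-one modules with $\partial z=xyz$ in \cite[Section~6]{QiCell}. Their differentials have diagonal entries, so they are not presented as cell modules. We therefore never rely on cellularity or on the Grothendieck group of the category of factorizations.

\subsection{Earlier work and the proofs}
The model for the construction is Heegaard Floer homology \cite{OS} in its bordered form \cite{LOT,MR}, where each arc carries at most one particle. Zhan \cite{Zh} proved its invariance combinatorially from Bene's relations among arc slides \cite{Be}, and we follow that plan. NilHecke algebras appear in a related Floer-theoretic role in \cite{ADLSZ}. The potential $W$ on symmetric polynomials comes from Khovanov--Rozansky homology and its colored version \cite{KR,Wu}. Our product is a specialization of the shuffle product of \cite{KS}, and Lemma~\ref{lem:leading} adapts the orbit filtration of \cite{Ri}. The slide complexes are modeled on Rickard complexes \cite{CR}.

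The Euler characteristic is identified through the Heisenberg homology of Blanchet--Palmer--Shaukat \cite{BPS}. De Renzi and Martel \cite{DM} matched this homology with Lyubashenko's representations, and Andreev \cite{An} extended it to a TQFT. Chen, Kuppum and Srinivasan \cite{CKS} related the resulting Hennings invariant to $\tau_\ell$. These results concern numbers and linear representations. Tian and Wang \cite{TW} obtain a homology from a Heegaard splitting and the Kauffman bracket, but it depends on the splitting. We know of no earlier Floer-type invariant satisfying \eqref{eq:main}.

\subsection{Organization}
Section~\ref{sec:prelim} defines the algebra of an arc system. Section~\ref{sec:slides} shows that its derived category does not depend on the arcs. Section~\ref{sec:handle} introduces the potential, constructs the handlebody objects and proves invariance. Section~\ref{sec:euler} computes the Euler characteristic.

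\section{Preliminaries on thick strand algebras}\label{sec:prelim}

\subsection{Arc systems}
Put $\kk=\mathbb F_2$. We write $\one(\cdot)$ for the indicator of a statement, and $\Res(X,Y)=\prod_{x\in X,\,y\in Y}(x-y)$.

Let $\Sigma$ be a compact oriented surface of genus $g\ge1$ with one boundary circle and a marked point $z$ on it. Order $\partial\Sigma\setminus z$ so that $\Sigma$ lies on the left. Arcs have their ends on $\partial\Sigma\setminus z$ and are taken up to isotopy. An \emph{arc system} is a family $\sA$ of $2g$ disjoint arcs cutting $\Sigma$ into a disk.

For ends $r<t$, the interval $[r,t]$ is a \emph{chord} from the arc of $r$ to the arc of $t$. A chord between consecutive ends is a \emph{segment}, and $s+1$ is the segment following $s$. No segment joins an arc to itself. Until \S\ref{sec:functors} we allow any family of disjoint arcs with this property.

Let $\sV$ consist of the chords and one identity $1_a$ for each arc $a$. We also write $[r,r]=1_a$ if $r\in a$. Products are read from left to right. We set $[r,t][t,t']=[r,t']$, and all other products of chords are zero. Each $v\in\sV$ has multiplicities $v_s\in\{0,1\}$ on the segments. For multiplicity vectors put
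\begin{equation}\label{eq:B}
B(d,d')=\sum_s d'_s\,(d_{s+1}-d_s).
\end{equation}
Thus $B([r,t],[r',t'])=\one(r'<r\le t')-\one(r'<t\le t')$.

\subsection{The algebra}
Fix $n\ge2$. Put $R=\kk[x_1,\dots,x_n]^{\mathfrak S_n}$ and $x_{jk}=x_j-x_k$. A \emph{configuration} is a tuple $\bv\in\sV^n$, and its indices are called \emph{particles}. It has a source and a target in $\mathbb N^{\sA}$, and a multiplicity $d=\sum_jv_j$. It determines alphabets $X_a$, $X_s$ and $X_v$, consisting of the variables of the particles that start on $a$, cover $s$, or sit on $v$.

Let $\cA^{\rm loc}$ be the space of $\mathfrak S_n$-equivariant functions from configurations to $\kk(x_1,\dots,x_n)$, with the product
\begin{equation}\label{eq:product}
(FF')(\bv)=\sum_{v'_jv''_j=v_j\ \forall j}F(\bv')F'(\bv'')\prod_{j\ne k}x_{jk}^{B(v'_j,v''_k)}.
\end{equation}
It is associative because $B$ is bilinear. Let $\cA(\bn,\bn')_d$ consist of the functions that are supported on source $\bn$, target $\bn'$ and multiplicity $d$, and are given there by a single polynomial in the elementary symmetric functions of the $X_a$ and the $X_s$. The sum of these spaces is $\cA=\cA(\sA)$.

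The elements of $R_\bn=\cA(\bn,\bn)_0=\bigotimes_a\Sym(X_a)$ are called \emph{dots}. The ring $R$ is central. For a chord $\rho$, let $E_\rho$ be the constant function $1$ in multiplicity $\rho$.

\begin{lem}\label{lem:algebra}
The space $\cA$ is a subalgebra of $\cA^{\rm loc}$. It is generated by the dots and the elements $E_s$ for segments $s$.
\end{lem}
\begin{proof}
First treat the $X_s$ as disjoint sets of independent variables. The shuffle product
\[
\sum_{X_s=Y_s\sqcup Y'_s}F(Y)F'(Y')\prod_s\frac{\Res(Y_{s+1},Y'_s)}{\Res(Y_s,Y'_s)}
\]
of symmetric polynomials is a symmetric polynomial. Here each source alphabet of $F'$ is written as the virtual alphabet obtained from $X_a$ by adding the $Y_s$ that arrive at $a$ and subtracting those that leave. Now specialize to a configuration. The numerator kills each term in which a particle crosses $s+1$ in the first factor and $s$ in the second. The remaining terms are those of \eqref{eq:product}.

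Since $B(s,s')=0$ for $s<s'$, functions $F_s(X_s)$ multiplied in increasing order of $s$ give their pointwise product. In multiplicity $ms$, the product of $x^{k_1}E_s,\dots,x^{k_m}E_s$ is $\det(x_i^{k_j})/\prod_{i<j}x_{ij}$, and these elements span $\Sym(X_s)$. Finally, the variable $x$ of the moving particle is the difference of a source dot and a target dot.
\end{proof}

\subsection{Leading terms}
Put $e(v,v')=1$ if $\{v,v'\}=\{[r,t],[r',t']\}$ with $r<r'\le t<t'$, and put $e(v,v')=0$ otherwise. Set
\[
e_\bv=\prod_{j<k}x_{jk}^{e(v_j,v_k)},\qquad R_\bv=\bigotimes_{v\in\sV}\Sym(X_v).
\]
Give the segments positive lengths, and define the weight $w(\bv)=-\sum_j\operatorname{length}(v_j)^2$.

\begin{lem}\label{lem:leading}
Filter $\cA$ by the functions supported on $\{w\ge c\}$. Evaluation identifies the associated graded space with $\bigoplus_\bv e_\bv R_\bv$, summed over $\mathfrak S_n$-orbits. In particular, $\cA$ is free of finite rank over $R$.
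\end{lem}
\begin{proof}
If $e(v_j,v_k)=1$, replace this pair by $[r,t']$ and $[r',t]$. This lowers $w$ and leaves all the $X_a$ and $X_s$ unchanged modulo $x_{jk}$. So a function vanishing on lighter configurations is divisible by $e_\bv$ at $\bv$.

Conversely, for each end $r$ choose a polynomial $F_r$ in the multiplicity of the chords of $\bv$ that start at $r$. On those chords it can take any value in $\bigotimes_t\Sym(X_{[r,t]})$. Multiply the $F_r$ in decreasing order of $r$, and suppose that the product is nonzero at $\mathbf y$.

Let $N_{\mathbf y}(s,s')$ count the chords of $\mathbf y$ covering both of the segments $s\le s'$. Such a chord crosses $s'$ in a factor $F_r$ with $r$ preceding $s$. Hence $N_{\mathbf y}\le N_\bv$. Equality forces $\mathbf y=\bv$ up to order, with each chord lying in the factor of its starting point. Since $-w$ is a positive combination of the numbers $N(s,s')$, the product is supported on $\bv$ and on heavier configurations. Its value at $\bv$ is $e_\bv\prod F_r$, because $B(v,v')=e(v,v')$ when $v$ starts later than $v'$. Multiplying by dots gives all of $e_\bv R_\bv$.
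\end{proof}

For an alphabet $X=X'\sqcup X''$, let $K(X)$ be the complex whose $i$-th term is $\Sym(X')\otimes\Sym(X'')$ with $|X''|=i$, and whose differential is
\[
(DF)(X',X'')=\sum_{x\in X''}\frac{F(X'\cup x,\,X''\setminus x)}{\Res(x,X''\setminus x)}.
\]
The determinants in the proof of Lemma~\ref{lem:algebra} identify $K(X)$ with the exterior algebra over $\Sym(X)$ on $1,x,\dots,x^{|X|-1}$. Under this identification $D$ is multiplication by the first generator. So $K(X)$ is exact if $X\ne\emptyset$.

\begin{lem}\label{lem:koszul}
Let $\rho=[p,q]$ be a chord.
\begin{enumerate}
\item[(i)] Suppose that the source has no particle on an arc with an end strictly inside $\rho$. Left multiplication by $E_\rho$ moves one particle along an arrow $[q,t]\to[p,t]$ with $t\ge q$.
\item[(ii)] Suppose that $\rho$ is a segment. Right multiplication by $E_\rho$ moves one particle along an arrow $[r,p]\to[r,q]$ with $r\le p$.
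\end{enumerate}
In either case, consider the longest arrow having a particle on its head or tail. On the spaces $e_\bv R_\bv$ it acts as the differential of $K(X)$, where $X$ is the alphabet of those particles.
\end{lem}
\begin{proof}
Let particle $j$ move. A particle on an identity contributes nothing. For a particle $k$ on a chord $[r_k,t_k]$, subtract the change in $e(v_j,v_k)$ from the exponent of $x_{jk}$ in \eqref{eq:product}. The result in the two cases is
\[
-\one(r_k=p,\ t_k\ge t)-\one(r_k=q,\ t_k>t),\qquad
-\one(t_k=q,\ r_k\le r)-\one(t_k=p,\ r_k<r).
\]
For the longest occupied arrow, this is $-1$ if $k$ is on its head and $0$ otherwise.
\end{proof}

\subsection{Gradings}\label{sec:gradings}
Let $C_n$ be the space of unordered $n$-point subsets of $\Sigma$. Let $\Pi$ be the quotient of its fundamental groupoid in which the clockwise half twist $\sigma$ is central. By \cite[Section~1]{BPS}, its vertex group is the Heisenberg group $\Heis$. This is a central extension of $H_1(\Sigma)$ by $\langle\sigma\rangle\cong\Z$, whose commutator is twice the intersection form.

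The subsets with $n_a$ points on each arc $a$ form a contractible cell $\Gamma_\bn$. A segment $s$ gives a path between cells: the point nearest the start of $s$ leaves its arc, follows $s$ and enters the next arc. Whenever both orders are defined, two such paths commute in $\Pi$, except that $(s+1)\,s=\sigma\,s\,(s+1)$. Let $s_1<s_2<\cdots$ be the segments. A function of multiplicity $d$ and polynomial degree $k$ is given the degree
\[
s_1^{d_1}s_2^{d_2}\cdots\,\sigma^{k+\sum_s\binom{d_s}2}\in\Pi.
\]
This grading is multiplicative. Indeed, \eqref{eq:product} adds $B(d,d')$ to the polynomial degree, and sorting the concatenated word produces $\sigma^{\sum d_{s+1}d'_s}$. When the product is nonzero, each interchange in the sorting is defined, since each particle crosses its segments in increasing order.

Fix a nowhere vanishing vector field on $\Sigma$, and grade the arcs as in \cite{HKK}. This orients each arc and gives each chord an additive \emph{Maslov degree} $|\rho|\in\Z$, which is odd exactly when $\rho$ joins its two arcs coherently. Thus $\cA$ is graded by $\Pi\times\Z$. A different vector field changes Maslov degrees by a homomorphism $H_1(\Sigma)\to2\Z$. This merely relabels all the gradings below.

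\subsection{Twisted complexes and functors}\label{sec:functors}
Let $\sA$ be an arc system. Regard $\cA$ as a category with objects $P_\bn$. A \emph{shift} of $P_\bn$ is a morphism of $\Pi\times\Z$ from a fixed base point to $\Gamma_\bn$. Let $\cT(\sA)$ be the DG category of finite one-sided twisted complexes of shifted objects.

The $\Pi$-degree of a morphism determines its multiplicity in $H_1(\Sigma,\bigcup\sA)$, and hence its Maslov degree. So there are \emph{preferred} Maslov shifts between which all morphisms have Maslov degree zero. Consequently $H^0\cT(\sA)$ is the bounded homotopy category of a Krull--Schmidt category, and $K_0\cT(\sA)$ is free over $\Z[\Heis]$ on the $P_\bn$.

A \emph{functor} will mean a strictly unital $R$-linear $A_\infty$-functor that is homogeneous for $\Pi\times\Z$. For the general formalism see \cite[Chapter~I]{Se}.

\begin{lem}\label{lem:functor}
Let $\mathcal B$ be a full subcategory of $\cA(\sA')$, and let $T_\bn\in\cT(\sA)$ be given for each of its objects. A graded $R$-algebra isomorphism $\mathcal B\cong H^*\End(\bigoplus T_\bn)$ is induced by a functor, which is unique up to homotopy equivalence. Functors on $\mathcal B$, and homogeneous transformations and homotopies between them, have only finitely many nonzero Taylor components.
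\end{lem}
\begin{proof}
The \emph{defect} of a homogeneous element is its Maslov degree minus the Maslov degree that its $\Pi$-degree prescribes in $\cA(\sA')$. The algebra $\mathcal B$ has defect zero. It is free over $R$, and so is its quotient by the $R$-span of the identities. The $k$-th Taylor component of a functor has defect $1-k$. Hence the successive obstructions to existence and uniqueness take values in cohomology of nonzero defect, which vanishes. The morphism complexes are finitely generated over $R$, so the defect is bounded on them. This gives the last assertion.
\end{proof}

\section{Arc slides}\label{sec:slides}
Let $p<q$ be consecutive ends of an arc system $\sA$. Suppose they lie on the arcs $a$ and $b$, whose other ends are $p'$ and $q'$. The \emph{forward slide} of $a$ over $b$ gives a system $\sA'$ in which $a$ is replaced by an arc $c$.

Let $\sA^*$ be $\sA$ together with a parallel copy $b^*$ of $b$. Its ends are $q_*$, just before $q$, and $q'_*$, just after $q'$. Put
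\[
\eta=[p,q_*],\qquad u=[q_*,q],\qquad u'=[q',q'_*].
\]
Then $c$ is $a\cup\eta\cup b^*$ pushed off the boundary. The chords of $\sA'$ are the chords of $\sA^*$ with no end at $p$ or $q_*$. Grade $a$, $b^*$ and $c$ compatibly, and grade $b$ parallel to $b^*$, so that $|\eta|=1$ and $|u|=|u'|=0$. For $\bn\in\mathbb N^{\sA'}$, let $\lambda_i\in\mathbb N^{\sA^*}$ place $i$ of the particles of $c$ on $b^*$ and the others on $a$.

\subsection{Subdividing an arc}
We have $E_\eta^2=0$, since $B(\eta,\eta)=-1$. Let
\[
C=\bigoplus_{\bn,\bn',i,i'}\cA(\sA^*)(\lambda_i,\lambda'_{i'}),\qquad D=[E_\eta,-].
\]

\begin{prop}\label{prop:subdivide}
Restriction to the configurations of $\sA'$, with $1_c$ read as $1_a$, gives a graded algebra isomorphism $H^*C\cong\cA(\sA')$.
\end{prop}
\begin{proof}
The differential moves one particle along an arrow $[r,p]\to[r,q_*]$ or $[q_*,t]\to[p,t]$. These arrows are disjoint, except that $1_a$ and $1_{b^*}$ both map to $\eta$. Choose generic lengths with $\eta$ very short. First filter $C$ by the weight computed with $\eta$ of length zero. A graded piece, which we call a \emph{block}, consists of the configurations having a given image when $\eta$ is contracted.

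Suppose that this image contains a chord with an end at the contracted point. The longest such chord determines an arrow that is occupied throughout the block. This arrow lowers $w$ by some $\epsilon$, and every other available arrow lowers $w$ by less. Filter the block by $w+\epsilon(i'-i)$. The graded differential is then the chosen arrow alone. By Lemmas~\ref{lem:leading} and~\ref{lem:koszul}, the block is acyclic.

In the remaining blocks only the particles on $1_a$, $1_{b^*}$ and $\eta$ vary. Filter by the number of particles on $1_a$, and apply Lemma~\ref{lem:koszul} to $1_{b^*}\to\eta$. Only the configuration with all these particles on $1_a$ survives. It is a configuration $\bv$ of $\sA'$, and it contributes $e_\bv R_\bv$, with the same $e_\bv$ as in $\sA'$.

For a fixed multiplicity modulo $\eta$, all survivors have the same value of $i'-i$. So the spectral sequence degenerates. Restriction kills coboundaries, and therefore embeds $H^*C$ in $\cA^{\rm loc}(\sA')$ with leading terms $e_\bv R_\bv$.

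The substitution $1_c=1_a+1_{b^*}$ defines an algebra map from $\cA^{\rm loc}(\sA')$ to the localized cocycles of $C$. Indeed, it preserves products and $B$, and $B(\eta,v)=B(v,\eta)=0$ for chords $v$ of $\sA'$. This map is a section of restriction. Hence the embedding is multiplicative.

In multiplicity $0$ or $s$ there is only one configuration of $\sA'$ with a given source. So the image contains all dots and all $E_s$, and it contains $\cA(\sA')$ by Lemma~\ref{lem:algebra}. The two have the same leading terms, so they are equal. Finally, regard the cells $\Gamma_{\lambda_i}$ as the pieces of $\Gamma_\bn$. The path $\eta$ becomes trivial, and each generator has the same degree on both sides.
\end{proof}

\subsection{Doubling an arc}
For $\lambda\in\mathbb N^{\sA^*}$, let $\bar\lambda\in\mathbb N^{\sA}$ be obtained by merging $b^*$ into $b$. Put
\[
P_\lambda=P_{\bar\lambda}\otimes_{R_{\bar\lambda}}R_\lambda\in\cT(\sA).
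\]
This is a finite sum of copies of $P_{\bar\lambda}$.

\begin{prop}\label{prop:double}
The objects $P_\lambda$ can be shifted so that the following hold.
\begin{enumerate}
\item[(i)] The algebra $\End(\bigoplus P_\lambda)$ has a filtration whose associated graded algebra is $\cA(\sA^*)$. The element $E_\eta$ has a lift $\delta$ with $\delta^2=0$.
\item[(ii)] The summands of $P_\lambda$ correspond to the interleavings of the points on $b$ and $b^*$. Their shifts are the paths that collapse the strip between these two arcs.
\end{enumerate}
\end{prop}
\begin{proof}
Think of $b$ and $b^*$ as two colors for a particle on $b$. The ring $R_\lambda$ is a Frobenius extension of $R_{\bar\lambda}$, whose trace sums $F/\Res(X_b,X_{b^*})$ over all colorings. Hence
\[
\Hom(P_\lambda,P_{\lambda'})=R_\lambda\otimes_{R_{\bar\lambda}}\cA(\bar\lambda,\bar\lambda')\otimes_{R_{\bar\lambda'}}R_{\lambda'}.
\]
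Its elements are functions on configurations with colored source and target. They compose by \eqref{eq:product}, with an extra factor $\Res(X_b,X_{b^*})^{-1}$ in the middle colors.

The colored elements of $\sV$ are exactly the elements of the set $\sV^*$ of $\sA^*$. Forgetting colors is the map $\pi$ that contracts $u$ and $u'$. Nonzero products in $\sV^*$ remain valid. Every other nonzero colored product has $u$ or $u'$ as a factor and lowers the multiplicity by $u+u'$. An example is $[r,q]\,u'=[r,q_*]$. We filter by the multiplicity of $u$.

\emph{Step 1: the graded product.} Define
\begin{align*}
\mu(v)&=\one(v\text{ starts at }q)+\one(v\text{ ends at }q')+\one(v=1_b),\\
\mu^*(v)&=\one(v\text{ starts at }q'_*)+\one(v\text{ ends at }q_*)+\one(v=1_{b^*}).
\end{align*}
Divide every function by $m_\bv=\prod_{j\ne k}x_{jk}^{\mu(v_j)\mu^*(v_k)}$. Since $\mu\mu^*=0$ on $\sV^*$, the degree of $m_\bv$ depends only on the source and multiplicity of $\bv$. Write $\partial_rv=\one(v\text{ ends at }r)-\one(v\text{ starts at }r)$. By \eqref{eq:B}, the form $B^*$ of $\sA^*$ satisfies
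\begin{equation}\label{eq:BB}
B^*(v,v')-B(\pi v,\pi v')=\partial_qv\,\partial_{q_*}v'+\partial_{q'_*}v\,\partial_{q'}v'.
\end{equation}
Consider products $v_j=v'_jv''_j$ and $v_k=v'_kv''_k$ in $\sV^*$. Let $m$ indicate that the middle color of $j$ is $b$, and let $m^*$ indicate that the middle color of $k$ is $b^*$. Put
\[
y=\partial_qv'_j,\quad z=\partial_{q'}v''_j,\qquad y^*=\partial_{q'_*}v'_k,\quad z^*=\partial_{q_*}v''_k.
\]
On $v'_j,v''_j,v_j$ the function $\mu$ takes the values $m-y$, $m+z$, $m-y+z$. The same holds for $\mu^*$ and $k$, with stars. The renormalization and the extra factor therefore change the exponent of $x_{jk}$ by
\[
(m-y)(m^*-y^*)+(m+z)(m^*+z^*)-(m-y+z)(m^*-y^*+z^*)-mm^*=yz^*+zy^*.
\]
Summed over $(j,k)$ and $(k,j)$, this is the correction \eqref{eq:BB}. So the associated graded algebra is a subalgebra of $\cA^{\rm loc}(\sA^*)$.

\emph{Step 2: generators.} The function $m_\bv E_s$ is one of the two resultants
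\[
\Res(X_b^{\rm source},X_{b^*}^{\rm target}),\qquad \Res(X_{b^*}^{\rm source},X_b^{\rm target}).
\]
It is the second if $s$ has an end at $q'$ or $q'_*$, and the first otherwise. Indeed, each resultant vanishes when a particle changes color in one direction, and counting colors leaves only the required configuration. Thus the associated graded algebra contains all $E_s$ and all dots, and hence contains $\cA(\sA^*)$. Put $\delta=m_\bv E_\eta$. No exceptional product has $\eta$ as a factor, so $\delta^2=0$.

\emph{Step 3: Hilbert series.} Order the elements of $\sV$ with source $b$ as follows: chords from $q$ by decreasing length, then $1_b$, then chords from $q'$ by increasing length. Put $\epsilon_1(v,v')=1$ if $\pi v$ and $\pi v'$ are distinct elements of this list, the earlier with source color $b$ and the later with source color $b^*$.

Next order the source-colored elements with target $b$, measuring lengths in $\sA^*$. First come chords into $q$ by decreasing length, then the identities with source colors $b^*$ and $b$, then chords into $q'$ by increasing length. Put $\epsilon_2=1$ for two distinct elements of this list, the earlier with target color $b^*$ and the later with target color $b$. In all other cases $\epsilon_1$ and $\epsilon_2$ are zero.

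Apply Lemma~\ref{lem:leading} to $\sA$, and expand the two Gaussian binomial coefficients by the $q$-Vandermonde identity. This shows that $\Hom(P_\lambda,P_{\lambda'})$ has the Hilbert series of $\bigoplus_\bv\prod_{j<k}x_{jk}^{e^*(v_j,v_k)}R_\bv$, where $e^*=e\circ\pi+\epsilon_1+\epsilon_2$. We claim that
\begin{equation}\label{eq:estar}
e^*(v,v')=e(v,v')+\mu(v)\mu^*(v')+\mu(v')\mu^*(v).
\end{equation}
For two chords other than $u$ and $u'$, examine their pairs of differently colored ends.
\begin{itemize}
\item For two starting points or two endpoints on the same side of the strip, $\epsilon_1+\epsilon_2$ restores what $e$ loses under $\pi$.
\item On opposite sides, $\epsilon_1+\epsilon_2$ counts the starting points $(q,q'_*)$ and the endpoints $(q_*,q')$.
\item For an endpoint and a starting point, $e\circ\pi$ exceeds $e$ exactly at $(q_*,q)$ and at $(q',q'_*)$.
\end{itemize}
These four pairs are the four terms of $\mu\mu^*$. If $v$ is $1_b$, $1_{b^*}$, $u$ or $u'$ and $v'$ is any other chord, then $e^*(v,v')$ is respectively $\mu^*(v')$, $\mu(v')$, $e(u,v')$ or $e(u',v')$. Among these four elements only the pair $(1_b,1_{b^*})$ contributes. This proves \eqref{eq:estar}. By Lemma~\ref{lem:leading} for $\sA^*$, the inclusion of Step~2 is an equality.

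\emph{Step 4: degrees.} Choose the shift of $P_\lambda$, by induction on $\lambda_{b^*}$, so that $E_u$ has the degree of the path $u$. The grading inherited from $\cA(\sA)$ and the grading of \S\ref{sec:gradings} on $\cA(\sA^*)$ differ by powers of $\sigma$, and both are multiplicative. They agree between objects with no particle on $b^*$. Commuting a generator past $E_u$ reduces the comparison to the least possible number of particles on $b^*$. Composing with $E_u$ or $E_{u'}$ then reduces it to $E_{u'}$, applied to $k$ particles on $b$.

In that case $(x^{k-1}E_{u'})E_u=\sum_jx_j^{k-1}/\prod_{i\ne j}x_{ji}=1$, so the two inherited degrees have product $\sigma^{1-k}$. The path $u'u$ carries one point counterclockwise around the strip, past the other $k-1$. It also equals $\sigma^{1-k}$. This proves (i).

The element $1\in R_\lambda\subset\Hom(P_\lambda,P_{\bar\lambda})$ has the degree of the path that collapses the strip when all points of $b^*$ are nearest to $q$. Interchanging a point of $b^*$ with the next point of $b$ multiplies this path by $\sigma$. The degrees so obtained are those of a Schubert basis of $R_\lambda$ over $R_{\bar\lambda}$. This proves (ii).
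\end{proof}

\subsection{The slide functor}
\begin{thm}\label{thm:slide}
There is an equivalence $\Phi:\cT(\sA')\to\cT(\sA)$ sending $P_\bn$ to
\[
T_\bn=\bigl(P_{\lambda_0}\xrightarrow{\ \delta\ }P_{\lambda_1}\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }P_{\lambda_{n_c}}\bigr).
\]
\end{thm}
\begin{proof}
By Proposition~\ref{prop:double}, $\End(\bigoplus T_\bn)$ is filtered with associated graded complex $C$. Within one homology class of paths, the graded pieces differ by multiples of $u+u'$. At most one of them has cohomology, because a chord of $\sA'$ covers $u$ exactly when it covers the segment ending at $p$. So Proposition~\ref{prop:subdivide} gives $H^*\End(\bigoplus T_\bn)\cong\cA(\sA')$, and Lemma~\ref{lem:functor} gives a fully faithful functor.

The \emph{leading term} $P_{\lambda_0}$ is $P_\bn$ with $c$ renamed $a$. The other terms have fewer particles on $a$. By induction on that number, the $T_\bn$ generate $\cT(\sA)$.
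\end{proof}

Let $\cM$ be the $n$-th Borel--Moore homology of $C_n$, relative to the subsets meeting a boundary interval that contains all the ends. We take coefficients in $\Z[\Heis]$, twisted by the sign of the permutation. Because of this twist, orientations of the arcs orient each cell $\Gamma_\bn$ without any ordering of its points. For the standard arc system the cells form a basis of $\cM$ \cite[Theorem~A]{BPS}.

\begin{cor}\label{cor:K0}
The maps $[P_\bn]\mapsto\Gamma_\bn$ are isomorphisms $K_0\cT(\sA)\cong\cM$ that commute with the slide functors.
\end{cor}
\begin{proof}
Pushing $c$ to the boundary along $\eta$ cuts $\Gamma_\bn$ into the cells $\Gamma_{\lambda_i}$. Collapsing the strip cuts each of these as in Proposition~\ref{prop:double}(ii). So the maps commute with slides. They are bijective for the standard system, and any two systems are joined by slides.
\end{proof}

\subsection{Relations}
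To a backward slide we assign the inverse of the corresponding forward functor. By Bene's theorem \cite{Be}, the relations among slides are generated by cancellation of inverses and the following loops.
\begin{itemize}
\item Two independent slides commute.
\item There are two mirror-image pentagons. Sliding an end of $a$ over $b$ and then over $c$ equals sliding $b$ over $c$, then $a$ over the new arc, then $b$ back.
\item If $a,b,c$ bound a triangle, three forward slides lead through $\{a,b\}$, $\{b,c\}$, $\{c,a\}$ and back to $\{a,b\}$.
\end{itemize}

\begin{thm}\label{thm:relations}
The functor of any closed sequence of slides is homotopy equivalent to an overall Maslov shift.
\end{thm}
\begin{proof}
Let $\Psi$ be the functor of one of the three kinds of loop. We first show that it fixes every $P_\bn$, up to a common Maslov shift.

\emph{Squares and pentagons.} The arcs can be ordered so that each slide moves an arc over a smaller one, and each arc keeps a subarc fixed throughout. Order the $\bn$ lexicographically, beginning with the largest arc. Each slide functor and its inverse send $P_\bn$ to a complex with one leading term $P_\bn$ and otherwise smaller terms. So does $\Psi$. The fixed subarcs show that its leading term is unshifted.

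Assume by induction that $\Psi$ fixes all smaller objects. Use preferred shifts, and take a minimal complex $Q\simeq\Psi P_\bn$. If its top degree were $k>0$, a summand $P'$ in that degree would be smaller and would give a nonzero map $P'[-k]\to Q$. This is impossible, since $P'\simeq\Psi P'$ and $\Hom(P'[-k],P_\bn)=0$. Dually, $Q$ has no terms in negative degrees. Being indecomposable, $Q$ equals $P_\bn$.

\emph{Triangles.} Fix the numbers of particles on the other arcs, and let $n_0$ particles remain. In each of the three systems $\{a,b\}$, $\{b,c\}$, $\{c,a\}$, let $Q_m$ have $m$ particles on the first arc and $n_0-m$ on the second. Allow only shifts by paths inside the triangle. These objects generate three subcategories, which the slide functors $\Phi_1,\Phi_2,\Phi_3$ identify. We have $\Psi=\Phi_1\Phi_2\Phi_3$.

In each subcategory $\Hom(Q_m,Q_{m'})=0$ for $m<m'$. So the subcategories $\mathcal F_{\le j}$ and $\mathcal F_{>j}$ generated by the corresponding $Q_m$ satisfy $\mathcal F_{\le j}={}^\perp\mathcal F_{>j}$. Leading terms give $\Phi_k\mathcal F_{\ge j}=\mathcal F_{\le n_0-j}$. Taking orthogonals, we obtain
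\[
\Psi\mathcal F_{>j}=\Phi_1\Phi_2\mathcal F_{<n_0-j}={}^\perp(\Phi_1\mathcal F_{\le j}).
\]
We claim that $\Hom(Q_m,\Phi_1Q_j)$ is acyclic for $m>j$. A particle starting on $a$ must sit on $1_a$, $\eta$ or $[p,q]$, and at most $j$ particles sit on $[p,q]$. So the arrow $1_a\to\eta$ is always occupied. The block argument of Proposition~\ref{prop:subdivide}, using only right multiplication, proves the claim.

Hence $\Psi^{-1}\mathcal F_{>j}\subset\mathcal F_{>j}$ for every $j$. Suppose by descending induction that equality holds for $j$. Then $\Psi^{-1}Q_j$ lies in $\mathcal F_{\ge j}\cap\mathcal F_{\le j}$, so it is a complex of free modules over a ring of dots. It is indecomposable and has no self-extensions of nonzero Maslov degree. It is therefore a shift of $Q_j$, which completes the induction. Corollary~\ref{cor:K0} shows that the shift in $\Pi$ is trivial. The Maslov shifts agree because the objects are connected by the homogeneous morphisms $E_s$.

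\emph{Morphisms.} Now $\Psi$ induces a graded $R$-linear automorphism of $\cA$. It fixes $E_s$, the only nonzero element of its degree. Extend scalars from $R$ to $\kk(x_1,\dots,x_n)$. Then $P_\bn$ splits into summands indexed by the assignments $(a_1,\dots,a_n)$ of particles to arcs, and dots act on each summand through its assignment. Send the class of a summand to
\[
[a_1]\otimes\dots\otimes[a_n]\in H_1(\Sigma,\partial\Sigma;\mathbb F_2)^{\otimes n}.
\]
Slides preserve this invariant, because $[c]=[a]+[b]$. So the automorphism fixes every summand, and hence every dot. It is the identity by Lemma~\ref{lem:algebra}, and Lemma~\ref{lem:functor} finishes the proof.
\end{proof}

\section{Matrix factorizations and handlebodies}\label{sec:handle}
From now on put $N=\ell-1$, $n=Ng$ and $W=\sum_jx_j^\ell\in R$.

\subsection{Factorizations}
Let $G$ be the quotient of $\Heis\times\Z$ by the relation $\sigma^\ell=[2]$. Since $\ell$ is odd, $\sigma$ and the Maslov shift $[1]$ generate an infinite cyclic central subgroup $\langle\st\rangle$, with $\sigma=\st^2$ and $[1]=\st^\ell$.

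Let $A\subset G$ be a subgroup. An \emph{$A$-periodic factorization} is a finite sum of objects $P_\bn$, with shifts defined modulo $A$, together with an endomorphism $D$ of degree $[1]$ such that $D^2=W$. No triangularity is imposed. The morphisms from an $A$-periodic to an $A'$-periodic factorization form a complex graded by $A\backslash G/A'$.

A functor with Taylor components $f_k$ acts on factorizations. One applies it to the terms and adds $\sum_kf_k(D,\dots,D)$ to the differential. This sum is finite by Lemma~\ref{lem:functor}. The new differential squares to $W$ by strict unitality and $R$-linearity. The same finiteness shows that homotopy equivalent functors give homotopy equivalent factorizations.

By Theorem~\ref{thm:relations}, we can therefore transport factorizations between arc systems. We write $\simeq$ for homotopy equivalence after transport and an overall shift.

\begin{lem}\label{lem:vanish}
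If every term $P_\bn$ of a factorization has $n_a\ge\ell$ for some arc $a$, then the factorization is contractible.
\end{lem}
\begin{proof}
The multiplicity-zero part $D_0$ of $D$ is a sum of factorizations of $W$ over rings $R_\bn$. By Newton's identities, $\partial W/\partial e_\ell(X_a)=\pm\ell=1$. Differentiating $D_0^2=W$ gives $h$ with $[D_0,h]=1$. Morphisms of positive multiplicity form a nilpotent ideal. So the null-homotopic endomorphism $[D,h]$ is invertible.
\end{proof}

In $N$ variables, the $\ell$-th power sum can be written as $\sum_{i=1}^{N/2}e_if_i$, where $f_i\equiv e_{\ell-i}$ modulo decomposables. Indeed, every monomial of weight $\ell$ contains some $e_i$ with $i\le N/2$, and the coefficient of $e_ie_{\ell-i}$ is $\pm\ell$. The $e_i$ and $f_i$ freely generate the symmetric polynomials. So the Koszul factorization of $\sum e_if_i$ has endomorphism cohomology $\kk$. We write $(\bS,d_\bS)$ for the tensor product of $g$ copies of it.

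\subsection{Lassos}
Let $\sB$ be a family of $g$ disjoint arcs with connected complement. Let $P_\sB$ carry $N$ particles on each of them. Call $b\in\sB$ \emph{innermost} if the chord $\rho$ between its ends contains no other end of $\sB$. Then $\theta_b=E_\rho$ is an endomorphism of $P_\sB$ supported on one configuration. It commutes with dots and has square zero. Put
\[
M(\sB,b)=(P_\sB\otimes\bS,\ d_\bS+\theta_b).
\]
This is periodic for the subgroup generated by $\deg\theta_b\cdot[-1]$.

Let $\alpha_1,\dots,\alpha_g\subset\Sigma$ be a cut system. A \emph{lasso} for $\alpha_i$ is an arc that follows a path from the boundary to one side of $\alpha_i$, circles once, and returns along the path. A \emph{lasso system} $\bb=(b_1,\dots,b_g)$ has one lasso for each curve, along disjoint paths in the complement of the curves. Each $b_i$ is innermost, and the elements $\theta_i=\theta_{b_i}$ commute. Put
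\begin{equation}\label{eq:L}
L(\bb)=(P_\bb\otimes\bS,\ d_\bS+\theta_1+\dots+\theta_g).
\end{equation}
This is periodic for the subgroup $A(\bb)\cong\Z^g$ generated by the elements $\deg\theta_i\cdot[-1]$.

\begin{lem}\label{lem:completion}
The objects $M(\sB,b)$ and $L(\bb)$ do not depend on the arc system containing $\sB$ or $\bb$.
\end{lem}
\begin{proof}
If the sliding arc is unoccupied, then $T_\bn=P_\bn$. The functor fixes the dots and the $\theta_i$, and its higher components vanish by defect. So it suffices to join two systems containing $\sB$ by slides of the other arcs.

Ideal triangulations containing $\sB$ are joined by flips of the other arcs \cite{Ha}. The arc systems inside a triangulation are the complements of the spanning trees of its dual graph. Two spanning trees avoiding $\sB$ are joined by exchanges of one edge. Each exchange amounts to sliding one arc across a polygon, one side at a time. Finally, an edge that is about to be flipped can be included in the tree.
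\end{proof}

The next lemma allows us to consider one curve at a time.

\begin{lem}\label{lem:rigid}
If $\bb$ and $\bb'$ are lasso systems with $M(\bb,b_1)\simeq M(\bb',b'_1)$, then $L(\bb)\simeq L(\bb')$.
\end{lem}
\begin{proof}
Chords run forward, so in $\End(P_\bb)$ no particle passes from one lasso to another. Thus
\begin{equation}\label{eq:End}
\End(P_\bb)=\bigotimes_{i=1}^g\ \bigoplus_{k_i=0}^N\Sym(X_{\rho_i})\otimes\Sym(X_{1_{b_i}}),\qquad|X_{\rho_i}|=k_i.
\end{equation}
Left and right multiplication by $\theta_i$ are both the differential of $K(X_{b_i})$. Hence, for $M=M(\bb,b_1)$, the cohomology $H^*\End(M)$ is the quotient of \eqref{eq:End} by the dots of positive degree.

Call $\mathbf k=(k_2,\dots,k_g)$ the \emph{weight}. Measure degrees in powers of $\st$, with each $\theta_i$ in degree $\ell$. The component $(k_1,\dots,k_g)$ begins in degree $\sum_i(\ell k_i+k_i(k_i-1))$. So $H^\ell\End(M)$ vanishes in weights with $|\mathbf k|\ge2$. In the $j$-th unit weight, $\theta_j$ is the only nonzero class of least degree.

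The same holds for $M'=M(\bb',b'_1)$. Let $F_0:M'\to M$ be a homotopy equivalence. The two endomorphism algebras have the same support in $H_1(\Sigma)/[\alpha_1]$, so their unit weights agree after renumbering. It follows that $F_0$ matches the classes and the degrees of $\theta'_j$ and $\theta_j$. In particular $A(\bb)=A(\bb')$.

Now construct a closed map $F=\sum F_{\mathbf k}:L(\bb')\to L(\bb)$ by induction on $|\mathbf k|$. The obstruction in weight $\mathbf k$ lies in $H^\ell\Hom(M',M)_{\mathbf k}$. For $|\mathbf k|=1$ it is the class of $F_0\theta_j-\theta'_jF_0$, which is zero. For $|\mathbf k|\ge2$ the group vanishes. Weights are bounded, so the sum is finite. The cone of $F$ is a perturbation of the contractible cone of $F_0$ by terms of positive weight. It is contractible as in Lemma~\ref{lem:vanish}.
\end{proof}

\subsection{Flips and handle slides}
We need to evaluate a slide functor on $M(\sB,\cdot)$ when $\sB\subset\sA'$ and the chord $\rho$ of the innermost arc does not cover $\eta$. An element of $\End(T_\bn)$ in the homology class $k\rho$ has multiplicity $k\,\pi\rho+j\,\pi\eta$ with $j\ge0$. Its Maslov degree is $k|\rho|+j$, so its defect is nonnegative. Hence the higher Taylor components vanish on dots and $\theta$. Therefore
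\begin{equation}\label{eq:strict}
\Phi M=(T_\bn\otimes\bS,\ \delta+d_\bS+\theta'),
\end{equation}
where dots act through $X_c=X_a\sqcup X_{b^*}$, and $\theta'$ is the unique cocycle of multiplicity $\pi\rho$ representing $\theta$.

\begin{lem}[Flip]\label{lem:flip}
Suppose that $b^+$ and $b^-$ are disjoint arcs that are innermost in $\sB_0\cup b^+$ and $\sB_0\cup b^-$ respectively. Suppose that, together with their chords, they bound an annulus disjoint from $\sB_0$. Then
\[
M(\sB_0\cup b^+,b^+)\simeq M(\sB_0\cup b^-,b^-).
\]
\end{lem}
\begin{proof}
Triangulate the annulus by two crossing arcs $a$ and $\tilde a$. They are joined by two segments $s^+$ and $s^-$, both from $a$ to $\tilde a$. Complete $\sB_0\cup\{a,\tilde a\}$ to an arc system using arcs outside the annulus. Sliding $a$ over $\tilde a$ along $s^\pm$ gives $b^\pm$, and the chord of $b^\pm$ projects to $s^\mp$.

For either slide, the terms of $T_\bn$ have $N-i$ particles on $a$ and $i$ particles on $\tilde a$. Its differential is $E_{s^\pm}$. The element $E_{s^\mp}$ commutes with this differential and restricts to $\theta$, so it equals $\theta'$. By \eqref{eq:strict}, both objects are transported to the same factorization, with differential $E_{s^+}+E_{s^-}+d_\bS$.
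\end{proof}

\begin{lem}[Slide]\label{lem:handle}
Let $\bb$ be a lasso system in which the ends of $b_2$ immediately precede those of $b_1$. Let $\sB$ be obtained from it by sliding $b_2$ forward over $b_1$. Then $M(\sB,b_1)\simeq M(\bb,b_1)$.
\end{lem}
\begin{proof}
Choose the arc system so that this slide is available, and apply \eqref{eq:strict}. The term $P_{\lambda_i}$ has $N+i$ particles on $b_1$. The map $\delta$ raises $i$, while $\theta'$ and $d_\bS$ preserve it. So the terms with $i>0$ form a subfactorization, which is contractible by Lemma~\ref{lem:vanish}. The component of $\theta'$ at $i=0$ is its restriction to the configurations of $\sA'$, namely $\theta_1$. Hence the quotient is $M(\bb,b_1)$.
\end{proof}

\begin{thm}\label{thm:handlebody}
Let $V$ be a handlebody whose boundary is $\Sigma$ capped by a disk. Up to $\simeq$, the object $L_V=L(\bb)$ is the same for all lasso systems of all cut systems of $V$.
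\end{thm}
\begin{proof}
First fix the cut system. Its complement is a disk with $2g$ holes. Any lasso system extends to $2g$ disjoint lassos, one around each hole. By Lemmas~\ref{lem:flip} and~\ref{lem:rigid}, the $2^g$ lasso systems in such a family give equivalent objects. By Artin's theorem, any two such families are joined by Hurwitz moves. Each move replaces a single lasso, and some lasso system avoids that one. So $L(\bb)$ depends only on the cut system.

Cut systems of $V$ are joined by isotopies and handle slides within $\Sigma$; see \cite[Propositions~2.2 and~7.1]{OS}. Suppose that $\alpha_2$ slides over $\alpha_1$ along a band. Join the boundary to the appropriate side of the band. This gives adjacent lassos $b_2,b_1$, and sliding $b_2$ forward over $b_1$ gives a lasso $c$ for the new curve.

Outside $c$, choose lassos $b_3,\dots,b_g$, and a lasso $b_1^-$ for the other side of $\alpha_1$. Then $\bb'=(b_1^-,c,b_3,\dots,b_g)$ is a lasso system for the new cut system. Lemmas~\ref{lem:handle} and~\ref{lem:flip} give
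\[
M(\bb,b_1)\simeq M(\{b_1,c,b_3,\dots,b_g\},b_1)\simeq M(\bb',b_1^-).
\]
Now apply Lemma~\ref{lem:rigid}.
\end{proof}

\subsection{The invariant}
Let $Y=V\cup V'$ be a Heegaard splitting of genus $g\ge1$. Let $\Sigma$ be $\partial V$ with a disk removed, and define
\[
\HH_\ell(Y)=H^*\Hom(L_V,L_{V'}).
\]
This space is graded by $A\backslash G/A'$, where $A$ and $A'$ are the two periodicity subgroups. They lift the kernels of the maps from $H_1(\Sigma)$ to $H_1(V)$ and $H_1(V')$. If $H_1(Y)$ is finite, the grading set consists of $|H_1(Y)|$ free orbits of $\langle\st\rangle$. For a homology sphere it is thus a $\Z$-torsor.

Let $\bar G$ be the quotient of $G$ by the $\ell$-th powers of the elements of $\Heis$. In this group $\st$ has order $2\ell$. If $|H_1(Y)|$ is prime to $\ell$, then $A\backslash\bar G/A'$ is a $\Z/2\ell$-torsor. These two torsors give the gradings in the main theorem.

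\begin{thm}\label{thm:invariant}
The space $\HH_\ell(Y)$ is finite-dimensional. Together with its relative gradings, it depends only on $Y$ up to isomorphism. Moreover, $\HH_\ell(S^3)\cong\kk$ and $\HH_\ell(Y\#Y')\cong\HH_\ell(Y)\otimes\HH_\ell(Y')$.
\end{thm}
\begin{proof}
Take $L_V=L(\bb)$ in an arc system containing $\bb$. The morphism complex is finitely generated over the dots of $P_\bb$. The generators $e_i$ and $f_i$ act null-homotopically on $\bS$, and hence on $L(\bb)$. So the cohomology is finite-dimensional. By Theorems~\ref{thm:relations} and~\ref{thm:handlebody}, it depends only on the splitting.

For a connected sum of splittings, concatenate arc systems on $\Sigma_1$ and $\Sigma_2$. The objects with $Ng_i$ particles on $\Sigma_i$ span the full subcategory $\cA(\sA_1)\otimes_\kk\cA(\sA_2)$, since no particle can cross the middle segment. By the uniqueness in Lemma~\ref{lem:functor}, a slide in $\Sigma_1$ acts on this subcategory as $\Phi\otimes\mathrm{id}$, and likewise for $\Sigma_2$. The objects \eqref{eq:L} are external tensor products and remain so under transport. This proves the K\"unneth formula for splittings.

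For the genus one splitting of $S^3$, take two arcs whose ends occur in the order $a,b,a,b$. Each is a lasso system, and we may take $L_V=L(b)$ and $L_{V'}=L(a)$. The only chord from $b$ to $a$ is the middle segment, and its products with the chords of $a$ and $b$ vanish. So $\Hom(L(b),L(a))=\End(\bS)$, whose cohomology is $\kk$. Stabilization therefore does not change $\HH_\ell$, and the Reidemeister--Singer theorem completes the proof.
\end{proof}

\section{The Euler characteristic and examples}\label{sec:euler}

\subsection{The quantum representation}
Let $U$ be the irreducible complex representation of $\bar G$, of dimension $\ell^g$, in which $\st$ acts by a primitive $2\ell$-th root of unity $\xi$. Commuting lifts of a basis of a Lagrangian have one-dimensional joint eigenspaces in $U$. Since the chords $\rho_i$ have odd Maslov degree, each subgroup $A(\bb)$ fixes exactly one line in $U$ and one line in $U^*$.

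Let $\mathcal N\subset GL(U)$ consist of the elements that normalize $\bar G$ and whose determinant is a root of unity. Each of them has finite order. A mapping class $f$ acts on $\bar G$, and this action is implemented by some $\psi(f)\in\mathcal N$. Put $\bar\rho(f)=f_*\otimes\psi(f)$ on $\cM\otimes_\Heis U$.

Call a cell \emph{small} if it has at most $N$ points on each arc, and let $\cM^{\rm sm}\subset\cM\otimes_\Heis U$ be the span of the small cells. It does not depend on the arc system. Indeed, the Gaussian coefficient $\binom{i+k}{i}$ in Proposition~\ref{prop:double}(ii) vanishes at $\xi^2$ when $i,k\le N<i+k$.

Let $V\cup V'$ be the standard splitting of $S^3$, with lasso systems $\bb$ and $\bb'$ that together form the standard arc system. Let $\mathfrak u$ be the small quantum group of $\mathfrak{sl}_2$ at level $\ell$, with counit $\varepsilon$. We use three known results.

\begin{enumerate}
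\item[(a)] The Kerler--Lyubashenko TQFT \cite{KL} assigns to $\Sigma$ the space $\mathfrak u^{\otimes g}$, with a projective action $\rho$ of the mapping class group. Its anomaly and the eigenvalues of nonseparating Dehn twists are roots of unity. It assigns $\varepsilon^{\otimes g}$ to $V$ and $1^{\otimes g}$ to $V'$. These are eigenvectors of the mapping classes that extend over the respective handlebody. Up to a root of unity, $\varepsilon^{\otimes g}\rho(f)1^{\otimes g}$ is the Hennings invariant of $V\cup fV'$.

\item[(b)] For a suitable $\xi$, the sum of the spaces $\cM^{\rm sm}$ over all $n$ is isomorphic to $\mathfrak u^{\otimes g}$ as a projective representation \cite[Theorem~6.1]{DM}. The cell with $k_j$ points on $b_j$ and $m_j$ points on $b'_j$, tensored with a standard basis vector of $U$, maps to a nonzero multiple of the tensor product of the elements $E^{N-m_j}T_{c_j}F^{(k_j)}$. Here the $T_c$ are the spectral idempotents of $K$. (In \cite{DM} our sign twist is absorbed into the action of $\sigma$.)

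\item[(c)] The Hennings invariant of a rational homology sphere $Y$ is $|H_1(Y)|\,\tau_\ell(Y)$ \cite[Theorem~1.1]{CKS}.
\end{enumerate}

By (b), $1^{\otimes g}$ lies in $\Gamma_{\bb'}\otimes U$, so it has $n=Ng$. On that summand, $\varepsilon^{\otimes g}$ kills each small cell having a point on $\bb$. The span of those cells is preserved by slides of the other arcs, so it depends only on $\bb$. Any two lasso systems of a handlebody differ by a mapping class that extends over it. By (a), the two statements therefore hold for every lasso system of $V'$ and of $V$, respectively.

\subsection{The handlebody vectors}
Choose $0\ne u'\in U$ fixed by $A(\bb')$, and $0\ne u^*\in U^*$ fixed by $A(\bb)$. For $Q\in\cT$, let $\langle P_\bb,Q\rangle\in\Z[\Heis]((\sigma))$ be the graded Euler characteristic of $\Hom(P_\bb,Q)$. It is invariant under slides. Its denominators are products of $1-\sigma^i$ with $i\le N$, so it can be evaluated in $U$. Using Corollary~\ref{cor:K0}, define a functional on $\cM^{\rm sm}$ by
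\[
\varphi([Q]\otimes v)=u^*\bigl(\langle P_\bb,Q\rangle\,v\bigr).
\]

\begin{lem}\label{lem:vectors}
The vector $1^{\otimes g}$ is a multiple of $\Gamma_{\bb'}\otimes u'$, and $\varphi$ is a multiple of $\varepsilon^{\otimes g}$.
\end{lem}
\begin{proof}
Write $1^{\otimes g}=\Gamma_{\bb'}\otimes v$. It has the same form for the system obtained by flipping $b'_i$. Expand both cells in the arcs $a,\tilde a$ of Lemma~\ref{lem:flip}. Compare the coefficients of the cells with no point and with one point on $\tilde a$. The two expansions use the paths $s^+$ and $s^-$, whose ratio is the $\Heis$-degree of $\theta'_i$. So this element fixes $v$. Hence $v$ is a multiple of $u'$.

Next we show that $\varphi$ kills every $P_\bn$ having a point on $\bb$. Compute $\langle P_\bb,P_\bn\rangle$ by Lemma~\ref{lem:leading}, and apply Lemma~\ref{lem:koszul}(i) to the chords $\rho_j$. If no arrow is occupied for any $j$, then all particles end strictly inside the chords $\rho_j$. This is impossible, as $\bn$ has a point on $\bb$. Group the configurations by the first $j$ with an occupied arrow, and by the longest such arrow. Since $u^*\deg\theta_j=-u^*$, each group contributes the Euler characteristic of an exact complex $K(X)$, which is zero.

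The two expansions in Lemma~\ref{lem:flip} agree modulo $A(\bb)$. So flipping a lasso does not change $\varphi$. Thus both $\varphi$ and $\varepsilon^{\otimes g}$ kill the small cells with a point on $\bb$ or on any of its flips.

These conditions determine a functional up to a scalar. To see this, choose arcs $a_i,\tilde a_i$ as in Lemma~\ref{lem:flip} for every $i$. In the system $\bb\cup\tilde{\mathbf a}$, the only small cell with no point on $\bb$ is $\Gamma_{\tilde{\mathbf a}}$. Starting from it, move one point from $\tilde a_i$ to $b_i$, or to the flip of $b_i$. The two resulting cells differ by
\[
(1+\sigma+\dots+\sigma^{N-1})\,\Gamma_{\tilde{\mathbf a}}\,(h_i-h'_i),
\]
where $h_i^{-1}h'_i$ lifts $\pm\alpha_i$. The first factor is nonzero at $\xi^2$. So the restriction of the functional to $\Gamma_{\tilde{\mathbf a}}\otimes U$ lies in a prescribed joint eigenspace for lifts of the $\alpha_i$. That eigenspace has dimension at most one.
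\end{proof}

\subsection{The Witten--Reshetikhin--Turaev invariant}
\begin{thm}\label{thm:euler}
If $H_1(Y)$ is finite of order prime to $\ell$, then \eqref{eq:main} holds.
\end{thm}
\begin{proof}
Write $Y=V\cup fV'$, and let $C=\Hom(L(\bb),L(f\bb'))$ in an arc system containing $\bb$. The periodicity subgroup of $L(f\bb')$ fixes $\psi(f)u'$. So
\[
\omega(x)=u^*\bigl(x\,\psi(f)u'\bigr)
\]
is a function on the grading set, and $\omega(\st x)=\xi\,\omega(x)$.

On each $\st$-orbit, the Hilbert series of $C$ and of its cohomology differ by $1+\st^{-\ell}$ times the Hilbert series of the coboundaries. The coboundaries form a finitely generated module over the dots of $P_\bb$, whose generators have degrees $\st^{2i}$ with $i\le N$. So their series has no pole at $\xi$. The sum $\sum_x\omega(x)\dim\HH_\ell(Y)_x$ can therefore be computed from $C$, ignoring the differential. By Corollary~\ref{cor:K0} and Lemma~\ref{lem:vectors},
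\begin{equation}\label{eq:sum}
\sum_x\omega(x)\dim\HH_\ell(Y)_x=c\,\varphi\bigl(\bar\rho(f)(\Gamma_{\bb'}\otimes u')\bigr)=c'\,\varepsilon^{\otimes g}\bar\rho(f)1^{\otimes g}.
\end{equation}
Here $c$ comes from the two copies of $\bS$, and neither $c$ nor $c'$ depends on $f$.

It remains to normalize. Write $\doteq$ for equality up to a root of unity. The Lagrangians of $V$ and $fV'$ are complementary modulo $\ell$. The group $\mathcal N$ is transitive on pairs of eigenlines for complementary Lagrangians. So some element of $\mathcal N$ preserves the line of $u^*$ and carries the line of $\psi(f)u'$ to that of $u'$. Elements of $\mathcal N$ have finite order, so $\omega(1)\doteq u^*(u')\ne0$. The left side of \eqref{eq:sum} is thus $\doteq u^*(u')\,\chi(Y)$, where $\chi(Y)$ is the left side of \eqref{eq:main}. Taking $f=\mathrm{id}$ and using $\HH_\ell(S^3)=\kk$ gives $c'\doteq u^*(u')$.

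On $\cM^{\rm sm}$, the operators $\bar\rho(f)$ and $\rho(f)$ differ by a scalar. The determinant of $\rho(f)$ there is a root of unity, by (a). So is that of $\bar\rho(f)$, since slides act by block triangular matrices with diagonal blocks in $\bar G$. Hence the scalar is a root of unity. By (a) and (c),
\[
\chi(Y)\doteq|H_1(Y)|\,\tau_\ell(Y).
\]
Both sides lie in $\mathbb Q(\xi)$, and every root of unity in this field is a power of $\xi$.
\end{proof}

\subsection{An example and the scope of the theorem}
\begin{example}
For $S^1\times S^2$ the two handlebodies coincide. By \eqref{eq:End},
\[
\HH_\ell(S^1\times S^2)\cong\bigoplus_{k=0}^{\ell-1}H^*(\mathrm{Gr}(k,\ell-1);\mathbb F_2),
\]
which has dimension $2^{\ell-1}$. The Hennings invariant of this manifold is zero.
\end{example}

\begin{rem}
Under the hypothesis of Theorem~\ref{thm:euler}, $\dim\HH_\ell(Y)$ is at least the absolute value of every Galois conjugate of $|H_1(Y)|\,\tau_\ell(Y)$. We have not fixed an absolute grading, defined maps for cobordisms, or treated even $\ell$ or coefficients other than $\mathbb F_2$. When $H_1(Y)$ is infinite or its order shares a factor with $\ell$, the space $\HH_\ell(Y)$ is still an invariant, but we make no claim about its Euler characteristic.
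\end{rem}

\end{document}
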